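\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{\mathsf{d}}
\newcommand{\hg}{\mathsf{T}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vw}{\mathbf{w}}
\DeclareMathOperator{\ord}{ord}

\title[Gel'fond's problem for quadratic exponents]
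{Irrationality of $2^{\sqrt2}\log 2$\\
and Gel'fond's problem for quadratic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the numbers
\[
2^{\sqrt2}\log2,\qquad 2^{\sqrt2}+\log2,\qquad
\sum_{m\ge1}\frac1{m^2-2}
\]
are irrational. Let $\beta$ be an algebraic integer of degree two, and
let $\log\alpha$ be a nonzero logarithm of an algebraic number.
Gel'fond's problem asks for the algebraic independence of $\log\alpha$
and $\alpha^\beta$. We exclude the relations that have small degree in
$\log\alpha$, whatever their degree in $\alpha^\beta$. Precisely, the
field $F=\Q(\alpha,\beta,\log\alpha,\alpha^\beta)$ has degree at least
two over $\Q(\beta,\alpha^\beta)$, and degree at least four unless it
is real. The proof applies Liouville's inequality for one interpolation
determinant at all the zeros of another. The constant that results is
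large enough because our interpolation theorem is asymptotically
sharp, and a Frobenius congruence pays for the derivatives of high
order which that theorem requires.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

\subsection{Background}

Let $\ell\ne0$ be a complex number for which $\alpha=e^\ell$ is
algebraic, and let $\beta$ be algebraic of degree $d\ge2$. The
Gel'fond--Schneider theorem \cite[Theorem~1.4]{Wa2} states that
$\alpha^\beta=e^{\beta\ell}$ is transcendental. A problem going back to
Gel'fond, and a special case of Schanuel's conjecture, is to show that
the numbers
\[
\ell,\quad\alpha^\beta,\quad\alpha^{\beta^2},\quad\dots,\quad
\alpha^{\beta^{d-1}}
\]
are algebraically independent. Gel'fond \cite{Ge} proved the
independence of $\alpha^\beta$ and $\alpha^{\beta^2}$ for cubic
$\beta$, and Diaz \cite{Di} proved that in general at least
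$\lfloor(d+1)/2\rfloor$ of the powers are independent. For $d=2$ this
bound is only the Gel'fond--Schneider theorem.

In the quadratic case, the problem concerns the pairs
$(u_1,u_2)=(1,\beta)$ and $(v_1,v_2)=(\ell,\beta\ell)$ and the four
exponentials $e^{u_iv_j}$. Brownawell \cite{Br} and Waldschmidt
\cite{Wa1} obtained transcendence degree two for such an array when
one of its rows is algebraic, but here each row contains a
transcendental number. Nesterenko's theorem on modular functions
\cite{Ne} solves the problem when $\alpha$ is a root of unity and
$\beta$ is imaginary. To our knowledge no other quadratic case is
known, and even the irrationality of $2^{\sqrt2}\log2$, of
$2^{\sqrt2}+\log 2$, and of $\pi\cot(\pi\sqrt2)$ has remained open.
Numbers of the last kind occur as sums of rational functions over the
integers, which Murty and Weatherby \cite{MW} study with the help of
conjectures of this type.

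We settle these irrationality questions. We do not solve Gel'fond's
problem in full, and we do not prove that the numbers above are
transcendental. For quadratic $\beta$, the two sides of the inequality
produced by Gel'fond's method have the same order of magnitude. We
shall see that their ratio can be made independent of $\alpha$, of
$\beta$, and of the coefficients of a supposed relation. It then
depends on a single degree, and when that degree is small the
inequality fails.

Several of the tools are due to others. Interpolation determinants
were introduced by Laurent \cite{La}. The use of algebraic
approximations in transcendence degree one is due to Roy and
Waldschmidt \cite{RW}, and the idea of exploiting the smallness of a
determinant to high order in the transcendental parameter is due to
Laurent and Roy \cite{LR}. Fel'dman's binomial polynomials, and Schwarz
lemmas for points close to a subspace, are treated in \cite{Wa2}. Our
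zero estimate follows the pattern of Philippon \cite{Ph}. For
asymptotic interpolation on algebraic groups, see Fischler and Nakamaye
\cite{FN}; widely separated weights also occur in \cite{OAI2}. Finally,
the row operation that turns a Frobenius congruence into divisibility
of a weighted determinant comes from OpenAI's work on Landau--Siegel
zeros \cite{OAI1}. It is explained by Banks \cite{Ba1}, and Kerr
\cite{Ke} and Banks \cite{Ba2} formulate it as a triangular change of
basis, as we do. We prove each of these ingredients in the form that we
need.

\subsection{Results}

From now on, $\beta\in\C$ is an algebraic integer of degree two, and
$K=\Q(\beta)$.

\begin{theorem}\label{thm:real}
Suppose that $\beta$ is real. Let $\alpha\in K$ be positive, with
$\alpha\ne1$, and let $\log\alpha$ be its real logarithm. Then
\[
\log\alpha\notin K(\alpha^\beta).
\]
In particular, the four numbers $1$, $\log\alpha$, $\alpha^\beta$,
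$\alpha^\beta\log\alpha$ are linearly independent over $K$.
\end{theorem}

Thus the sum, the product, and the quotient of $2^{\sqrt2}$ and
$\log2$ are irrational. Taking $\alpha=\pm1$ leads to series and
products.

\begin{theorem}\label{thm:series}
Let $g\in\Z[x]$ be monic, irreducible, and of degree two, and let
$d\in\Z$ be a nonsquare. Then
\[
\sum_{m\in\Z}\frac1{g(m)}\qquad\text{and}\qquad
\prod_{m\ge1}\Big(1-\frac d{m^2}\Big)
\]
are irrational. Moreover, neither is an algebraic number of degree two
or three.
\end{theorem}

The new cases are those in which $g$ has real roots, or $d>0$. In the
other cases, transcendence follows from \cite{Ne}. Both theorems are
instances of the next one.

\begin{theorem}\label{thm:main}
Let $\ell\in\C$ be nonzero, with $\alpha=e^\ell$ algebraic, and put
\[
y=e^{\beta\ell},\qquad F=\Q(\alpha,\beta,\ell,y).
\]
Then $[F:K(y)]\ge2$. If $F\not\subset\R$, then $[F:K(y)]\ge4$.
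\end{theorem}

For example, $\log2$ has degree at least four over $\Q(i,2^i)$.
Gel'fond's problem for $\beta$ is to show that $[F:K(y)]$ is infinite.
The proof of Theorem~\ref{thm:main} yields the following inequality.

\begin{theorem}\label{thm:precise}
In the notation of Theorem~\ref{thm:main}, suppose that $n=[F:\Q(y)]$
is finite. Put $\nu=1$ if $F\subset\R$, and $\nu=2$ otherwise. Then
\[
n\ge\frac{75\sqrt3\,\pi}{128}\,\nu=(3.188\ldots)\,\nu .
\]
\end{theorem}

\subsection{Outline of the proof}

If $n$ is finite, then $F$ is the function field of a curve over $\Q$,
and the inclusion $F\subset\C$ is a transcendental point $\theta$ of
that curve. We construct functions on the curve that are very small
near $\theta$, and we count their zeros in two ways. Constants are
given here up to factors arbitrarily close to one.

\medskip\noindent\textbf{The matrix.}
The columns are the functions $z^ke^{\lambda z}$ with
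$\lambda\in\Z[\beta]$, viewed as monomials on
$\C\times(\C^\times)^2$. The rows are derivatives at about $\pi S^2$
points $z=s\ell$ with $s\in\Z[\beta]$. We differentiate up to $HN$
times along the one-parameter subgroup, where $H=S^2/\sqrt{\log S}$,
and up to $N$ times across it. The entries are functions on the curve.
We write $M$ for the number of rows.

\medskip\noindent\textbf{The interpolation theorem.}
There are only slightly more columns than rows. Even so, at any given
point of the curve, with harmless exceptions, the matrix has rank $M$
once $N$ is large (Proposition~\ref{prop:rank}). A zero estimate at a
fixed scale supplies an ideal of finite codimension, and the powers of
this ideal supply the interpolation.

\medskip\noindent\textbf{The common divisor.}
The derivatives contribute a factor $\log N$ to the logarithmic size
of a minor, which would prevent us from taking $N$ large. Modulo a
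prime $p$, however, $p$ derivatives along the subgroup act as a single
invariant derivation. The minors therefore have a large common
divisor, and removing it cancels $\log N$. After division by $MN$, the
degree in $y$ of what remains is at most $\dg=S^2/(3\sqrt3)$, and its
logarithmic size is at most $\hg=\frac25H\log S$
(Proposition~\ref{prop:size}).

\medskip\noindent\textbf{The analytic estimate.}
At distance $e^{-u}$ from $\theta$, the points of the matrix lie close
to a line in $\C^3$. Each reduced minor is then at most $e^{-MNG(u)}$,
for an explicit concave function $G$ (Proposition~\ref{prop:small}).

\medskip\noindent\textbf{The two counts.}
Fix a nonzero reduced minor, and give the weight $G(u)$ to a zero at
distance $e^{-u}$ from $\theta$ or $\bar\theta$. Jensen's formula shows
that the total weight is at least $\frac{5\pi}{32}\nu MNS^2H\log S$.
At each zero some other minor, of much larger size, does not vanish,
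and Liouville's inequality bounds the total weight by $2n\dg\hg MN$.
The two bounds together give Theorem~\ref{thm:precise}.

\medskip

The sections have the following contents.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}ll@{}}
\S\ref{sec:deduce}&Theorems~\ref{thm:real}--\ref{thm:main} from
Theorem~\ref{thm:precise}\\
\S\ref{sec:matrix}&the curve, the parameters, and the matrix\\
\S\ref{sec:zero}&the zero estimate and the rank of the matrix\\
\S\ref{sec:primes}&the Frobenius congruence and the size of the minors\\
\S\ref{sec:small}&the analytic estimate\\
\S\ref{sec:proof}&Theorem~\ref{thm:precise}\\
\S\ref{sec:remarks}&the limits of the argument
\end{tabular}
\end{center}

\subsection{Conventions}

We put $\N=\{0,1,2,\dots\}$ and $\cO=\Z[\beta]$, and $p$ is a prime
number. The absolute logarithmic Weil height is written $h(\cdot)$.
For $\lambda\in\cO$, the integers $\lambda_1,\lambda_2$ are defined by
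$\lambda=\lambda_1+\lambda_2\beta$. We use two Euclidean norms on
$\cO$, given by
\[
\|\lambda\|^2=\lambda_1^2+\lambda_2^2,\qquad
\|s\|_*^2=s_2^2+(\beta s)_2^2 .
\]
Since $(\beta s)_2=s_1+s_2\operatorname{Tr}\beta$, each norm makes
$\cO$ isometric to the standard lattice $\Z^2$. Since
$(\lambda s)_2=\lambda_1s_2+\lambda_2(\beta s)_2$, we have
\begin{equation}\label{eq:dual}
|(\lambda s)_2|\le\|\lambda\|\,\|s\|_* .
\end{equation}

In \S\S\ref{sec:matrix}--\ref{sec:proof} we fix $\eps\in(0,\frac1{10})$.
The real parameter $S$ is large, and the integer $N$ is large in terms
of $S$. Constants $C$ and implied constants may depend on $\beta$,
$\ell$, $\eps$, and the choices made in \S\ref{sec:curve}. They do not
depend on $S$, on $N$, on a point of the curve, or on a choice of
minor. The symbols $o(1)$ and $\sim$ refer to $S\to\infty$, uniformly
in the point, in the minor, and in $N\ge N_0(S)$.

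\section{Logarithms, series, and products}\label{sec:deduce}

In this section we assume Theorem~\ref{thm:precise} and derive the
other three theorems. The number $y$ is transcendental by the
Gel'fond--Schneider theorem, so $[K(y):\Q(y)]=2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $[F:K(y)]$ is finite. Theorem~\ref{thm:precise}
gives $2[F:K(y)]>3\nu$. Hence $[F:K(y)]\ge2$ if $\nu=1$, and
$[F:K(y)]\ge4$ if $\nu=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Take $\ell=\log\alpha$. If $\ell\in K(y)$, then $F=K(y)$, contrary to
Theorem~\ref{thm:main}. Now suppose that
$a_0+a_1y+(a_2+a_3y)\ell=0$ with $a_i\in K$. As $\ell\notin K(y)$, both
$a_2+a_3y$ and $a_0+a_1y$ vanish, and so every $a_i$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
Let $\beta,\beta'$ be the roots of $g$, and take $\ell=2\pi i$, so that
$\alpha=1$. Since $\beta+\beta'\in\Z$, the partial fraction expansion
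of the cotangent gives
\[
\sigma:=\sum_{m\in\Z}\frac1{g(m)}
=\frac{\pi\cot\pi\beta'-\pi\cot\pi\beta}{\beta-\beta'}
=-\frac{2\pi\cot\pi\beta}{\beta-\beta'}
=-\frac{\ell}{\beta-\beta'}\cdot\frac{y+1}{y-1}.
\]
Thus $F=K(y,\sigma)$. This field is not real, so $\sigma$ has degree at
least four over $K(y)$, and therefore over $\Q$. For the product, take
$\beta=\sqrt d$ and $\ell=\pi i$, so that $\alpha=-1$. The product
equals $\sin(\pi\beta)/(\pi\beta)=(y-y^{-1})/(2\beta\ell)$, and the
same reasoning applies.
\end{proof}

\section{The curve and the matrix}\label{sec:matrix}

Until the end of \S\ref{sec:proof}, the hypotheses of
Theorem~\ref{thm:precise} are in force.

\subsection{The curve}\label{sec:curve}

Choose $\omega\in F$, integral over $\Z[y]$, with $F=\Q(y,\omega)$.
Choose a nonzero multiple $q\in\Z[y]$ of the discriminant of the
minimal polynomial of $\omega$, in such a way that the ring
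\[
R=\Z[y,\omega,1/q]
\]
contains $\beta$, $\alpha^{\pm1}$, $\ell^{\pm1}$, and $y^{-1}$. A
\emph{point} is a ring homomorphism $P\colon R\to\C$, and we write
$a_P$ for $P(a)$. The points form a Riemann surface $X$, possibly
disconnected, on which the elements of $R$ are holomorphic functions.
The map $P\mapsto y_P$ is an unramified covering of degree $n$ of the
complement in $\C$ of the zeros of $q$.

A point $P$ is \emph{algebraic} if $y_P$ is algebraic. Then $P(R)$
generates a number field, and the complex embeddings of this field
give the \emph{conjugates} of $P$. A nonzero $f\in R$ has a nonzero
norm to $\Q(y)$, so it has finitely many zeros on $X$, all algebraic.
The derivation $d/dy$ preserves $R$, and hence $f$ vanishes to the
same order at conjugate points.

Fix a power $q_1$ of $q$ for which $q_1\ell$ is integral over $\Z[y]$.
Its monic equation shows that
\begin{equation}\label{eq:ell}
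|(q_1\ell)_P|\le C\max(1,|y_P|)^C,\qquad h(\ell_P)\le C(1+h(y_P)),
\end{equation}
the first for all points and the second for algebraic points.

Let $\theta$ be the point given by the inclusion $R\subset\C$. Its
complex conjugate $\bar\theta$ equals $\theta$ exactly when $\nu=1$.
Fix $r_0\in(0,1)$ so small that $q$ has no zero in the closed disc of
center $y$ and radius $r_0$, and let $\Omega\subset X$ be the sheet
over this disc that contains $\theta$. If $\nu=2$, we also require
that $\Omega\cap\bar\Omega=\emptyset$. The \emph{depth} of a point is
defined by
\[
u(P)=u(\bar P)=\log\frac{r_0}{|y_P-y|}\quad(P\in\Omega),\qquad
u(P)=0\quad(P\notin\Omega\cup\bar\Omega).
\]

\subsection{The parameters}

Call $S$ \emph{admissible} if $|y-\zeta|>e^{-S}$ for every root of
unity $\zeta$ of order at most $S^3$.

\begin{lemma}\label{lem:admissible}
There are arbitrarily large admissible numbers $S$.
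\end{lemma}

\begin{proof}
A root of unity $\zeta$ of order $m$ excludes the compact, possibly
empty, interval $m^{1/3}\le S\le-\log|y-\zeta|$. These intervals form a
locally finite family. Distinct roots of unity of order at most $S^3$
are at least $S^{-6}$ apart, so no large $S$ lies in two of the
intervals. A half-line is connected and not compact, so it is not a
locally finite disjoint union of compact sets.
\end{proof}

We always take $S$ admissible, and we put
\[
H=\frac{S^2}{\sqrt{\log S}},\qquad
\Lambda_0=\frac35(1+\eps)^8H,\qquad \Lambda=\frac{\sqrt5}6\,S,\qquad
\rho(s)=1-\frac{\|s\|_*^2}{S^2}.
\]
The rows and the columns are indexed by
\begin{align*}
\cR_N&=\Big\{(s,t,b,c)\in\cO\times\N^3:\ \frac tH+b+c<N\rho(s)\Big\},\\
\cC_N&=\Big\{(k,\lambda)\in\N\times\cO:\
\frac k{\Lambda_0N}+\frac{\|\lambda\|^2}{\Lambda^2N^2}\le1\Big\}.
\end{align*}
We write $M=|\cR_N|$. The set $\cC_N$ consists of the lattice points in
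the $N$-th dilate of a convex body containing the origin. Hence it
increases with $N$, and
\begin{equation}\label{eq:convex}
\cC_N+\cC_{N'}\subset\cC_{N+N'} .
\end{equation}

\begin{lemma}\label{lem:count}
We have $M\sim\frac{\pi}{24}S^2HN^3$ and
\[
\sum_{\cR_N}\|s\|_*^2\sim\tfrac15S^2M,\qquad
\sum_{\cR_N}t\sim\tfrac15HNM,\qquad
\sum_{\cR_N}(b+c)\sim\tfrac25NM .
\]
Also $|\cC_N|\sim(1+\eps)^8M$ and
\[
\sum_{\cC_N}\|\lambda\|^2\sim\tfrac5{108}(1+\eps)^8S^2N^2M,\qquad
\sum_{\cC_N}k\sim\tfrac15(1+\eps)^{16}HNM .
\]
\end{lemma}

\begin{proof}
The number of points of $\Z^2$ of squared length at most $x$ is
asymptotic to $\pi x$. Therefore the vectors
$(\|s\|_*^2/S^2,\,t/(HN),\,b/N,\,c/N)$ become uniformly distributed,
with density $\pi S^2HN^3$, in the standard simplex of $\R^4$. This
simplex has volume $\frac1{24}$, and each coordinate has mean $\frac15$
on it. In the same way, the vectors
$(k/(\Lambda_0N),\,\|\lambda\|^2/(\Lambda N)^2)$ become uniformly
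distributed, with density $\pi\Lambda^2\Lambda_0N^3$, in the standard
triangle. The triangle has area $\frac12$, and each coordinate has mean
$\frac13$ on it. Finally,
$\frac\pi2\Lambda^2\Lambda_0=\frac\pi{24}(1+\eps)^8S^2H$.
\end{proof}

\subsection{The matrix}

Let $\mathsf A,\mathsf Y,\mathsf L$ be indeterminates. We define the
matrix $\mathcal M_N$ over
$\cO[\mathsf A^{\pm1},\mathsf Y^{\pm1},\mathsf L]$ whose entry in row
$(s,t,b,c)\in\cR_N$ and column $(k,\lambda)\in\cC_N$ is
\begin{equation}\label{eq:entry}
\binom{\lambda_1}b\binom{\lambda_2}c
\Big[\Big(\frac d{dz}+\lambda\Big)^tz^k\Big]_{z=s\mathsf L}\,
\mathsf A^{(\lambda s)_1}\mathsf Y^{(\lambda s)_2}.
\end{equation}
A \emph{minor} always means an $M\times M$ minor of $\mathcal M_N$. The
substitution $(\mathsf A,\mathsf Y,\mathsf L)\mapsto(\alpha,y,\ell)$
sends a Laurent polynomial $f$ over $\cO$ to an element of $R$, and we
write $f_P$ for the value of that element at a point $P$.

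\section{The zero estimate and interpolation}\label{sec:zero}

Call a point $P$ \emph{exceptional} if $y_P$ is a root of unity of
order at most $S^3$. The goal of this section is the following result,
in which the lower bound required of $S$ does not depend on $P$.

\begin{proposition}\label{prop:rank}
If $P$ is not exceptional, then $\mathcal M_N$ has rank $M$ at $P$ for
every $N$ that is sufficiently large in terms of $S$ and $P$.
\end{proposition}

\subsection{An auxiliary polynomial}

Fix such a point $P$. Consider the group
$\mathbb G=\C\times(\C^\times)^2$, written additively, with coordinate
ring $\cA=\C[z,x_1^{\pm1},x_2^{\pm1}]$. The operators
\[
\vartheta_1=x_1\frac\partial{\partial x_1},\qquad
\vartheta_2=x_2\frac\partial{\partial x_2},\qquad
D=\frac\partial{\partial z}+\vartheta_1+\beta_P\vartheta_2
\]
form a basis of its invariant derivations. For $s\in\cO$ put
\[
\chi(s)=\alpha_P^{s_1}y_P^{s_2},\qquad
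\gamma_s=\big(s_P\ell_P,\ \chi(s),\ \chi(\beta s)\big)\in\mathbb G .
\]
The map $s\mapsto\gamma_s$ is a homomorphism, and it is injective
because $\ell_P\ne0$. The value of \eqref{eq:entry} at $P$ is the
result of applying the linear form
\begin{equation}\label{eq:functional}
\phi\longmapsto
\Big(D^t\binom{\vartheta_1}b\binom{\vartheta_2}c\phi\Big)(\gamma_s)
\end{equation}
to the monomial $z^kx_1^{\lambda_1}x_2^{\lambda_2}$. Let $\cA_N$ be the
span of these monomials for $(k,\lambda)\in\cC_N$. It is stable under
$D$ and under translations.

For $\phi\in\cA$, let $\ord_s\phi$ be the least value of $t/H+b+c$ for
which $(D^t\vartheta_1^b\vartheta_2^c\phi)(\gamma_s)\ne0$. In local
coordinates where our three derivations are the partial derivatives,
this is a weighted order of vanishing. So $\ord_s$ is a valuation, and
$\ord_sD\phi\ge\ord_s\phi-1/H$.

Fix a positive integer $J=J(\eps)$ with $(1+2/J)^4<1+\eps$.

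\begin{lemma}\label{lem:aux}
There is a nonzero $\phi\in\cA_J$ with
$\ord_s\phi\ge(1+\eps)J(\rho(s)+\eps)$ for all $s\in\cO$.
\end{lemma}

\begin{proof}
Put $J'=(1+\eps)^2J$. There is one linear condition for each
$(s,t,b,c)$ with
\[
t/H+b+c+(1+\eps)J\|s\|_*^2/S^2<J' .
\]
As $S\to\infty$, the number of conditions is asymptotic to
\[
\frac{\pi S^2H}{2(1+\eps)J}\sum_{b+c<J'}(J'-b-c)^2
\le\frac{\pi S^2H(J'+2)^4}{24(1+\eps)J}
\le\frac\pi{24}(1+\eps)^7\Big(1+\frac2J\Big)^4S^2HJ^3 .
\]
The dimension of $\cA_J$ is asymptotic to
$\frac\pi{24}(1+\eps)^8S^2HJ^3$, which is larger.
\end{proof}

Put $j_0=\lfloor\eps H/8\rfloor$ and $S_0=\eps S/8$. For $i=1,2$, let
$\cF_i\subset\cA_J$ be the finite set of polynomials
\[
(D^j\phi)(\,\cdot+\gamma_r)\qquad
(0\le j\le ij_0,\ \ r\in\cO,\ \ \|r\|_*\le iS_0).
\]
If $\|s\|_*<S$ and $\|r\|_*\le2S_0$, then
$\rho(s+r)\ge\rho(s)-\eps/2-\eps^2/16$. Since $2j_0/H\le\eps/4$, it
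follows that
\begin{equation}\label{eq:order}
\ord_s\psi\ge(1+\eps)J\rho(s)\qquad(\psi\in\cF_2,\ \|s\|_*<S).
\end{equation}

\subsection{The zero estimate}

The integral curves of $D$ are the translates of
$w\mapsto(w,e^w,e^{\beta_Pw})$. The functions $w^ke^{\lambda_Pw}$, with
$k\in\N$ and $\lambda\in\cO$, are linearly independent. Consequently,
no nonzero element of $\cA$ vanishes on an open piece of an integral
curve.

\begin{lemma}\label{lem:coprime}
The elements of $\cF_1$ have no common irreducible factor in $\cA$.
\end{lemma}

\begin{proof}
Let $Q$ be such a factor. If $Q$ divided $DQ$, it would vanish on the
integral curve through any of its zeros. So $Q\nmid DQ$, and $D$ lowers
a positive multiplicity of $Q$ by exactly one. Hence $Q^{j_0+1}$
divides $\phi(\,\cdot+\gamma_r)$ whenever $\|r\|_*\le S_0$.

If two monomials of $Q$ have different exponents in $x_1$ or in $x_2$,
this gives $j_0+1\le2\Lambda J$, which is false for large $S$.
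Otherwise $Q$ is a unit times $z-z_0$ for some $z_0\in\C$. Then $\phi$
is divisible by $(z-z_0-r_P\ell_P)^{j_0+1}$ for $\gg S^2$ values of
$r$. This is impossible too, as the degree of $\phi$ in $z$ is $O(H)$.
\end{proof}

\begin{lemma}\label{lem:finite}
The elements of $\cF_2$ have only finitely many common zeros in
$\mathbb G$.
\end{lemma}

\begin{proof}
Suppose that they all vanish on an irreducible curve $Z$. By
Lemma~\ref{lem:coprime}, some linear combination $\phi'$ of the
elements of $\cF_1$ is coprime to $\phi$. For $j\le j_0$ and
$\|r\|_*\le S_0$, both $D^j\phi$ and $D^j\phi'$ vanish on the curve
$Z_r=Z+\gamma_r$.

The curves $Z_r$ are distinct. Otherwise $Z+\gamma_r=Z$ for some $r$
with $0<\|r\|_*\le2S_0$. An algebraic subgroup of $\mathbb G$ is the
product of a subgroup of $\C$ and a subgroup of $(\C^\times)^2$. Since
$r_P\ell_P\ne0$, the stabilizer of $Z$ then contains $\C\times\{(1,1)\}$.
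So $Z$ is a coset of this group, and $\chi(r)=\chi(\beta r)=1$. Thus
$\chi$ is trivial on $r\cO$, which contains $m\beta$ for
$m=|N_{K/\Q}(r)|$. This gives $y_P^m=1$ with $1\le m\le S^3$, whereas
$P$ is not exceptional.

Let $\xi$ be one of the coordinates $z,x_1,x_2$ that is not constant on
$Z$, and consider the surface $V=\{\xi=\xi_0\}$ for a general
$\xi_0\in\C^\times$. The polynomials $\phi$ and $\phi'$ have finitely
many common zeros on $V$. Moreover, $V$ meets each $Z_r$ at a point
that lies on none of the other translates, and at which $Z_r$ is
smooth, transverse to $V$, and not tangent to $D$. The last condition
can be met because $Z_r$ contains no piece of an integral curve.

Near such a point, the flow of $D$ sweeps $Z_r$ out into a smooth
analytic surface, on which $\phi$ and $\phi'$ vanish to order at least
$j_0+1$ along $Z_r$. This surface meets $V$ in a smooth arc, and both
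polynomials vanish to order at least $j_0+1$ on the arc. Their local
intersection multiplicity on $V$ is therefore at least $j_0+1$. The sum
of these multiplicities over $r$ is $\gg HS^2$.

On the other hand, after multiplication by monomials, $\phi$ and
$\phi'$ have degree $O(H)$ in $z$ and degree $O(S)$ in each $x_i$.
B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$ bounds the sum of
the multiplicities on $V$ by $O(HS)$. For large $S$ this is a
contradiction.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Let $\fa\subset\cA$ be the ideal generated by $\cF_2$. By
Lemma~\ref{lem:finite} it has finite codimension, so
$\cA=\cA_{N_1}+\fa$ for some $N_1$. Then $\fa^j/\fa^{j+1}$ is spanned
by the products of $j$ elements of $\cF_2$ with one element of
$\cA_{N_1}$. These products lie in $\cA_{jJ+N_1}$ by \eqref{eq:convex}.
Hence
\[
\cA=\cA_{(\mu-1)J+N_1}+\fa^\mu\qquad(\mu\ge1).
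\]
Take $\mu=\lceil N/((1+\eps)J)\rceil$. For large $N$ we have
$(\mu-1)J+N_1\le N$, so that $\cA=\cA_N+\fa^\mu$.

By \eqref{eq:order}, every $\psi\in\fa^\mu$ satisfies
$\ord_s\psi\ge N\rho(s)$ for $\|s\|_*<S$. The $M$ linear forms
\eqref{eq:functional} indexed by $\cR_N$ therefore vanish on $\fa^\mu$.
They are linearly independent on $\cA$, because an element of $\cA$ can
have prescribed jets at finitely many distinct points. So they are
linearly independent on $\cA_N$.
\end{proof}

\section{Minors divisible by many primes}\label{sec:primes}

\subsection{The common divisor}

Define
\[
\Pi=\prod_{(s,t,b,c)\in\cR_N}\ \prod_{p>H}p^{\lfloor t/p\rfloor}.
\]

\begin{lemma}\label{lem:frob}
Every minor is divisible by $\Pi$ in
$\cO[\mathsf A^{\pm1},\mathsf Y^{\pm1},\mathsf L]$.
\end{lemma}

\begin{proof}
Fix $p>H$, and write $\partial=d/dz$ and
$\lambda^{[p]}=\lambda_1+\lambda_2\beta^p$. We have
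$\lambda^p\equiv\lambda^{[p]}\pmod{p\cO}$, and $\partial^p$ maps
$\cO[z]$ into $p\,\cO[z]$. Hence the operator
$(\partial+\lambda)^p-\lambda^{[p]}$ also maps $\cO[z]$ into
$p\,\cO[z]$.

In the row $(s,t,b,c)$, put $j=\lfloor t/p\rfloor$ and replace
$(\partial+\lambda)^t$ by
\[
(\partial+\lambda)^{t-jp}\big((\partial+\lambda)^p-\lambda^{[p]}\big)^j
=\sum_{i=0}^j(-1)^i\binom ji(\lambda^{[p]})^i(\partial+\lambda)^{t-ip}.
\]
The new row is divisible by $p^j$. The polynomial
$(\lambda^{[p]})^i\binom{\lambda_1}b\binom{\lambda_2}c$ in
$\lambda_1,\lambda_2$ is a $K$-linear combination of the polynomials
$\binom{\lambda_1}{b'}\binom{\lambda_2}{c'}$ with $b'+c'\le b+c+i$.
Because $p>H$, the indices $(s,t-ip,b',c')$ belong to $\cR_N$. So the
new row is the old row plus a combination of rows with smaller $t$.
Performing this replacement in every row is a unitriangular operation,
and it changes no minor. Each minor is thus divisible by the $p$-part
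of $\Pi$, for every $p>H$.
\end{proof}

We call $f=\Delta/\Pi$, where $\Delta$ is a minor, a \emph{reduced
minor}. The estimates $\sum_{p\le x}(\log p)/p=\log x+O(1)$ of Mertens
and $\sum_{p\le x}\log p=O(x)$ of Chebyshev give, for $1\le t\le HN$,
\[
\sum_{p>H}\Big\lfloor\frac tp\Big\rfloor\log p
\ge t\log\frac tH-O(t)\ge t\log N-O(HN).
\]
In the last step we used $t\log(HN/t)\le HN$. Therefore
\begin{equation}\label{eq:Pi}
\log\Pi\ge\log N\sum_{\cR_N}t-O(HMN).
\end{equation}

\subsection{Degree and size}

Put
\[
\dg=(1+\eps)^5\frac{S^2}{3\sqrt3},\qquad
\hg=\frac25(1+\eps)^{16}H\log S .
\]
Our choice of $H$ ensures that
\begin{equation}\label{eq:slack}
H=o(\dg)\qquad\text{and}\qquad S^2=o(\hg).
\end{equation}
The \emph{length} of a Laurent polynomial over $\cO$ is the sum of the
absolute values of its coefficients, maximized over the two embeddings
of $K$.

\begin{proposition}\label{prop:size}
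In a reduced minor, the exponents of $\mathsf Y$ have absolute value at
most $\frac12\dg MN$, those of $\mathsf A$ are $O(S^2MN)$, and those of
$\mathsf L$ are $O(HMN)$. The length of a reduced minor is at most
$\exp(\hg MN)$.
\end{proposition}

\begin{proof}
A term in the expansion of a minor matches the rows with distinct
columns. By \eqref{eq:dual}, the Cauchy--Schwarz inequality, and
Lemma~\ref{lem:count}, the exponent of $\mathsf Y$ in such a term has
absolute value at most
\[
\Big(\sum_{\cR_N}\|s\|_*^2\Big)^{1/2}
\Big(\sum_{\cC_N}\|\lambda\|^2\Big)^{1/2}
\sim(1+\eps)^4\frac{S^2}{6\sqrt3}MN .
\]
The bounds for $\mathsf A$ and $\mathsf L$ follow from
$(\lambda s)_1=O(S^2N)$ and $k=O(HN)$.

In either embedding we have $|s|\le CS$ and $|\lambda|\le CSN$, and
also $k\le CS^2N$. The bracket in \eqref{eq:entry} thus has length at
most
\[
\sum_{j}\binom tjk^j(CSN)^{t-j}(CS)^{k-j}\le(C'SN)^t(CS)^k .
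\]
Since $b\le N$, we have
$|\binom{\lambda_1}b|\le(CSN)^b/b!\le(eCS)^N$, and likewise for
$\binom{\lambda_2}c$. As $\log M!=O(HMN)$, the logarithm of the length
of a minor is at most
\[
\log(SN)\sum_{\cR_N}t+\log S\sum_{\cC_N}k+O(HMN).
\]
On subtracting \eqref{eq:Pi}, the terms in $\log N$ cancel. By
Lemma~\ref{lem:count}, what is left is
\[
\big(\tfrac15+\tfrac15(1+\eps)^{16}+o(1)\big)MNH\log S,
\]
and this is at most $\hg MN$ for large $S$.
\end{proof}

\section{Minors near the transcendental point}\label{sec:small}

Put
\[
U=\frac{125\pi}{128}S^2H\log S,\qquad u_\tau=\frac U{(1+\tau)^3},\qquad
G(u)=\frac25\int_0^{1/\eps}\min(u,u_\tau)\,d\tau .
\]
The function $G$ is constant for $u\ge U$. For $0<u<U$ its derivative
is $\frac25\min(1/\eps,\,(U/u)^{1/3}-1)$. Hence
\begin{equation}\label{eq:G}
G(u)\le\frac u\eps\quad(u\ge0),\qquad
G(u)\le\frac35U^{1/3}u^{2/3}-\frac25u\quad(0\le u\le U).
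\end{equation}

\begin{lemma}\label{lem:schwarz}
Let $S^{3/2}\le u\le U$ and $2\le E\le S^2$. For every reduced minor
$f$ and every $P\in\Omega$ with $u(P)\ge u$, we have
\[
\frac{\log|f_P|}{MN}\le
-\Big(\frac34+o(1)\Big)\Big(\frac\pi4S^2Hu^2\log E\Big)^{1/3}
+\Big(\frac25+o(1)\Big)u+O(ES^2+H\log S),
\]
uniformly in $u$ and $E$.
\end{lemma}

\begin{proof}
By continuity, $\alpha_P=\alpha$ and $\beta_P=\beta$ on $\Omega$. Also
$\ell_P=\ell+O(e^{-u})$, and $y_P=e^{\beta\ell+\delta}$ with
$\delta=O(e^{-u})$. Define entire functions of $\vw=(w_0,w_1,w_2)$ by
\[
\Phi_{k,\lambda}(\vw)=w_0^k\exp(\lambda w_0+\lambda_1w_1+\lambda_2w_2),
\]
and define points of $\C^3$ by
\[
\vw(s)=\big(s\ell_P,\ \ s(\ell-\ell_P)+\delta s_2,\ \
\beta s(\ell-\ell_P)+\delta(\beta s)_2\big).
\]
At $\vw(s)$ the exponential equals
$\exp(\lambda s\ell+\delta(\lambda s)_2)
=\alpha^{(\lambda s)_1}y_P^{(\lambda s)_2}$. The value of
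\eqref{eq:entry} at $P$ is therefore $\cL\,\Phi_{k,\lambda}$, where the
linear form $\cL$ attached to the row $(s,t,b,c)$ is
\[
\cL\,\Phi=\Big(\partial_0^t\binom{\partial_1}b\binom{\partial_2}c\Phi\Big)
(\vw(s)),\qquad \partial_i=\frac\partial{\partial w_i}.
\]

Put $B=CS$ and $\eta=CSe^{-u}$, with $C$ so large that $|w_0|\le B$ and
$|w_1|,|w_2|\le2\eta$ on the polydisc of center $\vw(s)$ and radii
$(1,\eta,\eta)$, for every $s$ with $\|s\|_*<S$. If
$\binom xb=\sum_ia_ix^i$ and $b\ge1$, then
\[
\sum_i|a_i|\,i!\le\sum_i|a_i|\,b^i=\binom{2b-1}b\le4^b .
\]
Since $\eta<1$, Cauchy's inequalities give
\[
|\cL\,\vw^{\vm}|\le t!\,(4/\eta)^{b+c}B^{m_0}(2\eta)^{m_1+m_2}
\qquad(\vm\in\N^3).
\]
Cauchy's inequalities on the polydisc of center $0$ and radii
$(2EB,1,1)$ show that the coefficient of $\vw^{\vm}$ in
$\Phi_{k,\lambda}$ has absolute value at most
$(2EB)^{k-m_0}\exp(O(ES^2N))$. In the product of these two bounds, the
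factor that depends on $\vm$ is
\[
2^{-m_0-m_1-m_2}e^{-W(\vm)},\qquad
W(\vm)=m_0\log E+(m_1+m_2)v,
\]
where $v=\log(1/(4\eta))\sim u$.

Write $f=\Delta/\Pi$, and expand each column of $\Delta_P$ in its
Taylor series. A term in which two columns use the same monomial
vanishes. Let $W_*$ be the least sum of $W$ over $M$ distinct elements
of $\N^3$. Since $\sum_{\vm}2^{-m_0-m_1-m_2}=8$ and
$k\log(2EB)=O(NH\log S)$, we obtain
\[
|\Delta_P|\le M!\,8^Me^{-W_*}
\exp\big(O(MN(ES^2+H\log S))\big)\prod_{\cR_N}t!\,(4/\eta)^{b+c}.
\]
By \eqref{eq:Pi} and $t!\le(HN)^t$, we have
$\sum_{\cR_N}\log t!\le\log\Pi+O(MNH\log S)$. Lemma~\ref{lem:count}
now gives
\begin{equation}\label{eq:expand}
\log|f_P|\le-W_*+\big(\tfrac25+o(1)\big)MNu+O\big(MN(ES^2+H\log S)\big).
\end{equation}

It remains to bound $W_*$. By comparing unit cubes with a simplex, we
see that the number of $\vm$ with $W(\vm)\le x$ is at most
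$(x+\log E+2v)^3/(6v^2\log E)$. The $j$-th smallest value of $W$ is
thus at least $(6jv^2\log E)^{1/3}-\log E-2v$. Summing over $j\le M$,
we find that
\[
W_*\ge\tfrac34M(6Mv^2\log E)^{1/3}-O(Mu).
\]
Here $6M\sim\frac\pi4S^2HN^3$, and $Mu=o(MNu)$. The lemma follows from
\eqref{eq:expand}.
\end{proof}

\begin{proposition}\label{prop:small}
For every reduced minor $f$ and every point $P$ with $u(P)\ge S^{3/2}$,
we have
\[
\log|f_P|\le-(1-\eps)MN\,G(u(P)).
\]
\end{proposition}

\begin{proof}
As $|f_{\bar P}|=|f_P|$, we may assume that $P\in\Omega$. We apply
Lemma~\ref{lem:schwarz} with $u=\min(u(P),U)$, noting that
$G(u)=G(u(P))$.

\emph{Case 1: $u\le S^4/\log S$.} Take $E=2$. The quantity
$(S^2Hu^2)^{1/3}$ is at least $u(\log S)^{1/6}$, and it is also at
least $S^{7/3}/\log S$. The negative term in the lemma therefore
dominates the others, and for large $S$ the bound is at most $-u/\eps$.
By \eqref{eq:G}, this is at most $-G(u)$.

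\emph{Case 2: $u>S^4/\log S$.} Take $E=S^2/(\log S)^2$. The error term
is $o(u)$, and
\[
\frac\pi4S^2H\log E\sim\frac\pi2S^2H\log S=\Big(\frac45\Big)^3U .
\]
Since $U^{1/3}u^{2/3}\ge u$, the bound of the lemma is
$-(1+o(1))(\frac35U^{1/3}u^{2/3}-\frac25u)$. The assertion again
follows from \eqref{eq:G}.
\end{proof}

\section{Proof of Theorem~\ref{thm:precise}}\label{sec:proof}

We first limit how closely the conjugates of an algebraic point can
cluster at $\theta$. The parameter $N$ does not appear in the
statement, which allows us to choose it separately for each point.

\begin{proposition}\label{prop:liouville}
Let $P$ be an algebraic point, and let $P_1,\dots,P_m$ be its
conjugates. Then
\[
\frac1m\sum_{i=1}^mG(u(P_i))\le(1+2\eps)\big(\hg+\dg\,h(y_P)\big).
\]
\end{proposition}

\begin{proof}
If $P$ is exceptional, then $u(P_i)\le S$ for every $i$, because $S$ is
admissible. The left side is then at most $S/\eps\le\hg$.

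Otherwise, Proposition~\ref{prop:rank} provides a large $N$ and a
reduced minor $f$ with $f_P\ne0$. Let $v$ be a place of the number
field generated by $P(R)$, with $|\cdot|_v$ extending a standard
absolute value of $\Q$. Put $\epsilon_v=1$ if $v$ is Archimedean, and
$\epsilon_v=0$ if not. The coefficients of $f$ are algebraic integers,
so Proposition~\ref{prop:size} gives
\[
\frac{\log|f_P|_v}{MN}\le\epsilon_v\hg
+\frac{\dg}2\big|\log|y_P|_v\big|
+CS^2\big|\log|\alpha_P|_v\big|+CH\log^+|\ell_P|_v .
\]
The right side is nonnegative. At the embedding that gives $P_i$, we
may add to it the quantity $S^{3/2}/\eps-(1-\eps)G(u(P_i))$. This
follows from Proposition~\ref{prop:small} if $u(P_i)\ge S^{3/2}$, and
from \eqref{eq:G} otherwise. The product formula and \eqref{eq:ell} now
yield
\[
\frac{1-\eps}m\sum_{i=1}^mG(u(P_i))
\le\hg+O(S^2)+\big(\dg+O(H)\big)h(y_P).
\]
We conclude by \eqref{eq:slack}, since $(1-\eps)^{-1}<1+2\eps$.
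\end{proof}

The point $\theta$ is not exceptional. By Proposition~\ref{prop:rank}
we may therefore fix a large $N$ and a reduced minor $f$ with
$f_\theta\ne0$. We regard $f$ as a nonzero element of $R$, and we let
$\cZ$ be the multiset of its zeros on $X$.

\begin{lemma}\label{lem:zeros}
We have
\begin{equation}\label{eq:zeros}
|\cZ|\le(1+o(1))\,n\dg MN,\qquad
\sum_{P\in\cZ}h(y_P)\le(1+o(1))\,n\hg MN .
\end{equation}
Moreover, for every $u\ge S^{3/2}$,
\begin{equation}\label{eq:jensen}
\sum_{P\in\cZ}\min(u(P),u)\ge\nu MN\big((1-\eps)G(u)-O(\hg)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $e_1,e_2,e_3$ be the largest absolute values of the exponents of
$\mathsf A,\mathsf Y,\mathsf L$ in the reduced minor. Fix a positive
integer $a$ such that $a\alpha$ and $a/\alpha$ are algebraic integers.
Then
\[
f^*=a^{e_1}y^{e_2}q_1^{e_3}f
\]
is integral over $\Z[y]$, and it has the same zeros on $X$ as $f$. By
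Proposition~\ref{prop:size} and \eqref{eq:ell},
\begin{equation}\label{eq:fstar}
\frac{\log|f^*_P|}{MN}\le\hg+O(S^2)+\big(\dg+O(H)\big)\log^+|y_P|
\qquad(P\in X).
\end{equation}
The norm of $f^*$ to $\Q(y)$ is $\Psi(y)$ for a nonzero polynomial
$\Psi\in\Z[x]$, and $\Psi(x)=\prod_{y_P=x}f^*_P$ whenever $q(x)\ne0$.
By \eqref{eq:fstar} and \eqref{eq:slack}, the degree of $\Psi$ is at
most $(1+o(1))n\dg MN$, and its logarithmic Mahler measure is at most
$(1+o(1))n\hg MN$. The numbers $y_P$ with $P\in\cZ$ occur, with
multiplicity, among the roots of $\Psi$. The sum of the heights of all
the roots is at most the logarithmic Mahler measure. This proves
\eqref{eq:zeros}.

Let $I(u)$ be the mean of $\log|f_P|$ over the circle
$\{P\in\Omega:u(P)=u\}$. The leading coefficient of $\Psi$ is a nonzero
integer, so the mean of $\log|\Psi(x)|$ over $|x-y|=r_0$ is at least
$\deg\Psi\cdot\log r_0$. On each of the $n$ sheets over this circle we
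have $\log|f^*|\le C\hg MN$ by \eqref{eq:fstar}, and
$\log|f^*/f|\le CS^2MN$. It follows that $I(0)\ge-C\hg MN$. Jensen's
formula and Proposition~\ref{prop:small} give
\[
\sum_{P\in\cZ\cap\Omega}\min(u(P),u)=I(0)-I(u)
\ge MN\big((1-\eps)G(u)-O(\hg)\big).
\]
If $\nu=2$, the disjoint disc $\bar\Omega$ contributes the same amount,
as $\cZ$ is stable under complex conjugation. This proves
\eqref{eq:jensen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
We estimate
\[
\Sigma=\frac1{MN}\sum_{P\in\cZ}G(u(P))
\]
from both sides. The multiset $\cZ$ is a union of complete sets of
conjugates. Summing Proposition~\ref{prop:liouville} over these sets
and using \eqref{eq:zeros}, we get
\begin{equation}\label{eq:upper}
\Sigma\le(1+2\eps+o(1))\,2n\dg\hg
=(1+2\eps+o(1))(1+\eps)^{21}\frac{4n}{15\sqrt3}\,S^2H\log S .
\end{equation}

For the lower bound, we apply \eqref{eq:jensen} with $u=u_\tau$ and
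integrate over $0\le\tau\le1/\eps$. This is allowed because
$u_\tau\gg U$. By the definition of $G$,
\[
\Sigma\ge\nu(1-\eps)\cdot\frac25\int_0^{1/\eps}G(u_\tau)\,d\tau-O(\hg).
\]
The integral can be evaluated exactly:
\[
\frac25\int_0^{1/\eps}G(u_\tau)\,d\tau
=\frac4{25}\int_0^{1/\eps}\!\!\int_0^{1/\eps}
\min(u_\tau,u_{\tau'})\,d\tau\,d\tau'
=\frac{4U}{25}\int_0^{1/\eps}\frac{2\tau\,d\tau}{(1+\tau)^3}
=\frac{4U}{25(1+\eps)^2}.
\]
Since $\hg=o(U)$, we obtain
\begin{equation}\label{eq:lower}
\Sigma\ge\frac{1-\eps+o(1)}{(1+\eps)^2}\cdot\frac{5\pi\nu}{32}\,S^2H\log S .
\end{equation}
Compare \eqref{eq:upper} with \eqref{eq:lower}. Let $S\to\infty$
through admissible values, as Lemma~\ref{lem:admissible} permits, and
then let $\eps\to0$. The result is
\[
\frac{4n}{15\sqrt3}\ge\frac{5\pi\nu}{32},
\]
which is the inequality of the theorem.
\end{proof}

\section{Remarks}\label{sec:remarks}

\begin{remark}
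The two relations \eqref{eq:slack} make the constant absolute. The
first hides the degree of $\ell$ as a function on the curve. The second
hides the heights of $\alpha$ and $\beta$ and the coefficients of the
equation of the curve. Both can hold because $H$ may be placed strictly
between the orders $S^2/\log S$ and $S^2$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:real} requires a constant greater than $2$ in
Theorem~\ref{thm:precise}, so the zero estimate can afford to lose very
little. Proposition~\ref{prop:rank} loses only the factor $(1+\eps)^8$,
but it gives no control on $N$. Lemma~\ref{lem:frob} makes this
harmless. Without it, $\hg$ would contain a term $\frac15H\log N$, and
Proposition~\ref{prop:liouville} would say nothing.
\end{remark}

\begin{remark}
The bounds \eqref{eq:upper} and \eqref{eq:lower} have the same order in
$S$, and for this reason the argument stops at small $n$. The degree
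$n$ counts the constants of $F$ as well. If $2^{\sqrt2}\log2$ were
algebraic of degree $m$ over $\Q(\sqrt2)$, we would have $n=2m$, and
only $m=1$ is excluded. To reach transcendence, or Gel'fond's problem
itself, along these lines, one would have to improve one of the two
bounds by an unbounded factor.
\end{remark}

\end{document}
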